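\documentclass[11pt,letterpaper]{amsart}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{example}[theorem]{Example}

\newcommand{\cO}{\mathcal O}
\newcommand{\cI}{\mathcal I}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\NS}{\operatorname{NS}}
\newcommand{\End}{\operatorname{End}}

\title[K\"ahler manifolds without divisors]{Pseudo-effective Line Bundles on Compact K\"ahler Manifolds Without Divisors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
This paper has three results.
\begin{enumerate}
\item On a compact K\"ahler manifold without divisors, of any dimension and uniruled or not, every pseudo-effective line bundle is numerically trivial.
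\item A compact K\"ahler fourfold without divisors has torsion canonical bundle, or has a finite \'etale cover that is a bundle of homogeneous surfaces over a K3 surface or a torus.
\item A uniruled compact K\"ahler $n$-fold without subvarieties of codimension one or two exists if and only if $n\ge5$.
\end{enumerate}
The first rests on a Liouville theorem for plurisubharmonic functions on principal bundles, together with the recent abundance theorems.
\end{abstract}
\maketitle

\section{Introduction}

Campana, Demailly and Verbitsky \cite{CDV} showed that a compact K\"ahler threefold without nontrivial subvarieties is a torus, and Campana \cite{Cam26} treated fourfolds without subvarieties. Vikash \cite{Vik} allowed curves. For a compact K\"ahler fourfold $X$ with no divisors and no surfaces, he proved that $K_X$ is torsion if it is pseudo-effective, and that $X$ is not uniruled.

The subject has moved quickly since then. Hacon and Wang \cite{HW}, building on \cite{HX,OAIa,OAIb}, obtained good minimal models for compact K\"ahler klt pairs. This gives Vikash's first statement in every dimension, with no hypothesis on surfaces. For other line bundles, the best result we know is \cite[Theorem 1.2]{OAIc}: if $X$ has algebraic dimension zero and $K_X$ is pseudo-effective, then every \emph{nef} line bundle on $X$ is numerically trivial. The hyperk\"ahler case is also contained in \cite{EM}.

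These results assume that $K_X$ is pseudo-effective. Uniruled manifolds without divisors exist already in dimension three: examples are $\PP(T_S)$ for a K3 surface $S$ with trivial Picard group, and Toma's $\PP^1$-bundles over tori, discussed in \cite{Vik}. We treat all manifolds without divisors and all pseudo-effective line bundles, and we find the dimensions in which Vikash's second statement holds.

\subsection{Main Results}

\begin{theorem}\label{thm:main}
Let $X$ be a compact K\"ahler manifold without divisors. Then every pseudo-effective line bundle $L$ on $X$ has $c_1(L)=0$ in $H^2(X,\R)$.
\end{theorem}

Equivalently, \emph{a compact K\"ahler manifold contains a divisor if and only if it carries a nonzero closed positive $(1,1)$-current with rational class}. In particular the hypothesis cannot be weakened. We prove a more precise statement for real classes.

\begin{theorem}\label{thm:real}
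Let $X$ be a compact K\"ahler manifold without divisors. There is a finite \'etale cover $X'\to X$, with Albanese map $\alpha:X'\to A$, such that every closed positive $(1,1)$-current on $X'$ with class in $\NS(X')_\R$ equals $\alpha^*\theta_0$ for a constant semipositive form $\theta_0\in\NS(A)_\R$.
\end{theorem}

An irrational $\theta_0$ can be nonzero; see Example \ref{ex:real}. Next we remove the hypothesis on surfaces from the classification in \cite{Vik}.

\begin{theorem}\label{thm:four}
Let $X$ be a compact K\"ahler fourfold without divisors. Then some finite \'etale cover of $X$ is one of the following:
\begin{enumerate}
\item a torus, an irreducible holomorphic symplectic manifold, or the product of a K3 surface with a K3 surface or a two-dimensional torus;
\item a holomorphic fibre bundle over a K3 surface or a two-dimensional torus, with fibre $\PP^2$, $\PP^1\times\PP^1$, or $\PP^1\times B$ for an elliptic curve $B$.
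\end{enumerate}
\end{theorem}

The manifolds in (2) contain surfaces, so this recovers Vikash's second statement. That statement fails in every higher dimension.

\begin{theorem}\label{thm:examples}
Let $n\geq1$. There is a uniruled compact K\"ahler $n$-fold without subvarieties of codimension one or two if and only if $n\ge5$. Moreover, there is a compact K\"ahler fivefold whose only proper subvarieties of positive dimension are the fibres of a $\PP^1$-bundle structure.
\end{theorem}

Theorems \ref{thm:main}--\ref{thm:four} use recent preprints, through the statements collected in Theorem \ref{thm:inputs}. The examples in Theorem \ref{thm:examples} do not. We do not determine, for general $n$, the least $c$ such that the absence of subvarieties of codimension at most $c$ excludes uniruledness.

\subsection{Idea of the proof}
Let $X\dashrightarrow Y$ be the rational quotient. Minimal model theory describes the positive currents coming from $Y$, so the problem is to show that a positive current with class in $\NS(X)_\R$ vanishes on the fibres. Following Fujiki \cite{Fuj}, we write an open part of $X$ as $P/H$, where $P$ is a principal bundle under a linear algebraic group $G$ and has no nonconstant meromorphic functions. The current becomes a plurisubharmonic function on $P$. The group $G$ need not be reductive, and the function may be singular and degenerate along the fibres.

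Kiselman's minimum principle makes the degenerate directions algebraic, and we divide by a normal subgroup $N$ to remove them. The $L^2$ holomorphic forms on $G/N$ then give a positively curved vector bundle. Its determinant comes from $Y$, and this forces $G/N$ to be solvable. A solvable group is too small to carry a nonzero class on the fibres. The principle that such positivity forces flatness is familiar from \cite{HPS,HoP}.

The examples are twistor deformations, in the sense of Verbitsky \cite{Ver96}, of projective bundles on Hilbert squares of K3 surfaces.

\subsection{Notation and conventions}
Manifolds are connected and subvarieties are irreducible. We write $a(X)$ for the algebraic dimension, $\NS(X)_\R$ for the real span of the Chern classes of line bundles, and psh for plurisubharmonic.

Our noncompact spaces $U$ come as Zariski open subsets of compact ones, and subvarieties and meromorphic maps refer to the compactification. A function $u$ on $U$ has \emph{logarithmic growth} if $u+C\log|s|^2$ is bounded above for some $C$, where $s$ defines the boundary of a smooth compactification with divisorial boundary. A \emph{real character} of a linear algebraic group $H$ is an element of $\operatorname{Hom}(H,\C^*)\otimes\R$, viewed as a function $\sum t_j\log|\chi_j|$.

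If $X$ has no divisors, then $a(X)=0$, every normal finite cover of $X$ is \'etale, and every nonempty Zariski open $X_0\subset X$ has complement of codimension at least two. In particular $H^2(X,\R)\to H^2(X_0,\R)$ is injective, and closed positive $(1,1)$-currents extend from $X_0$ to $X$.

\section{Preliminaries}

\subsection{Minimal models}

\begin{theorem}\label{thm:inputs}
\leavevmode
\begin{enumerate}
\item \textup{(\cite{Ou}; \cite[Theorem 1.1, Corollary 1.2]{HW})} A non-uniruled compact K\"ahler manifold has pseudo-effective canonical bundle. It is bimeromorphic to a strongly $\Q$-factorial terminal compact K\"ahler space with semiample canonical bundle.
\item \textup{(\cite[Theorem 1.2]{OAIc})} If $Z$ is a compact K\"ahler manifold with $a(Z)=0$ and $K_Z$ pseudo-effective, then every nef line bundle on $Z$ has zero real Chern class.
\item \textup{(Cone theorem, \cite[Theorem 0.5]{HaP} with \cite{Ou}; see also \cite{HX})} If the adjoint class of a $\Q$-factorial compact K\"ahler generalized klt pair is pseudo-effective and nonnegative on all curves, then it is nef.
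\end{enumerate}
\end{theorem}

Strongly $\Q$-factorial means that every reflexive sheaf of rank one has an invertible reflexive power.

The rational quotient $f:X\dashrightarrow Y$ of a compact K\"ahler manifold is almost holomorphic, its general fibre $F$ is projective and rationally connected, and $Y$ is not uniruled \cite{Cam04}. It has a model $\tilde f:\tilde X\to Y$ that is a projective morphism of compact K\"ahler manifolds \cite{CH}.

\subsection{Multiplier ideals and singular metrics}
For a quasi-psh function $u$, let $\cI(u)$ be the ideal of germs $g$ with $|g|^2e^{-u}$ integrable.

\begin{lemma}\label{lem:average}
Let $(u_p)$ be a measurable family of quasi-psh functions on a compact manifold, with uniform upper bounds and uniform lower bounds on $dd^cu_p$. Let $\kappa$ be a probability measure such that $u=\int u_p\,d\kappa(p)\not\equiv-\infty$. Suppose that $\cI(mu_p)=\cI_m$ for all $m\ge1$ and almost all $p$. Then $\cI(ku)\subset\cI_k$ for all $k\geq1$.
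\end{lemma}

\begin{proof}
For a divisorial valuation $v$, the generic Lelong number $v(u_p)$ equals $\lim v(\cI_m)/m$ \cite{BFJ}. Call this number $c_v$. Near a general point of the corresponding divisor $\{z=0\}$ we have $u_p\le c_v\log|z|^2+C$, with $C$ independent of $p$. Hence $v(u)\ge c_v$ for every $v$. The valuative description of multiplier ideals \cite{BFJ}, together with strong openness \cite{GZ}, now gives $\cI(ku)\subset\cI(ku_p)$.
\end{proof}

A singular Hermitian metric on a vector bundle is \emph{semipositive} if $\log|s|^2$ is psh for every local section $s$ of the dual bundle. Tensor products and exterior powers preserve this property \cite{PT}. We use the positivity of direct images \cite{PT}, \cite[Theorem 21.1]{HPS}: if $q:M\to U$ is a projective surjective morphism of complex manifolds and $(L,h)$ is semipositive, then the $L^2$ metric on $q_*(K_{M/U}\otimes L\otimes\cI(h))$ is semipositive.

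\begin{lemma}\label{lem:connection}
Let $\theta$ be a smooth closed semipositive $(1,1)$-form. Let $h$ be a singular metric on a vector bundle, with smooth flat determinant, such that $he^{-u}$ is semipositive for local potentials $u$ of $\theta$. If $\xi$ is a holomorphic vector field in the kernel of $\theta$, then the Chern derivative $\nabla_\xi$ has holomorphic coefficients. If $\theta=0$, then $h$ is smooth and flat.
\end{lemma}

\begin{proof}
Work locally with the metric $g$ dual to $he^{-u}$. Its entries are bounded and its determinant is smooth and positive, so $g^{-1}$ is bounded too. By Raufi \cite[Theorem 1.6]{Rau}, $g^{-1}\partial g$ is $L^2$, and $\Theta=\bar\partial(g^{-1}\partial g)$ is the weak limit of the Griffiths seminegative curvatures $\Theta_\nu$ of regularizations of $g$. For any vector field $\zeta$ and any $t>0$, Cauchy--Schwarz gives
\[
|\Theta_\nu(\xi,\bar\zeta)|\le -C\bigl(t\operatorname{tr}\Theta_\nu(\xi,\bar\xi)+t^{-1}\operatorname{tr}\Theta_\nu(\zeta,\bar\zeta)\bigr).
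\]
The traces converge to a constant multiple of $\theta$. Letting $\nu\to\infty$ and then $t\to\infty$ gives $\Theta(\xi,\bar\zeta)=0$. Thus $g^{-1}\xi g$ is holomorphic, and so is $\xi u$. If $\theta=0$, this applies to all $\xi$. Then $\partial h=h\Gamma$ with $\Gamma$ holomorphic, so $h$ is smooth and flat.
\end{proof}

\subsection{Tori}

\begin{lemma}\label{lem:torus}
Let $A=V/\Lambda$ be a complex torus with $a(A)=0$, and let $\theta_0\in\NS(A)_\R$ be semipositive. Then $K=\ker\theta_0$ has dense image in $A$. If $\theta_0$ is rational, it is zero.
\end{lemma}

\begin{proof}
Let $J$ be the complex structure, and let $M$ be the smallest $\Q$-algebraic subgroup of $\operatorname{GL}(\Lambda\otimes\Q)$ whose real points contain all $e^{tJ}$. It is connected and fixes $\NS(A)$, so it preserves $\theta_0$ and $K$. The smallest rational subspace $R\supset K$ is stable under $M(\Q)$, which is Zariski dense in $M$. Hence $R$ is $M$-stable, and in particular complex.

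Identify $V/R$ with the $\theta_0$-orthogonal complement of $R/K$ in $V/K$. This gives an $M$-invariant K\"ahler form on $V/R$. It is a real combination of rational $M$-invariant forms, all of type $(1,1)$, so the corresponding quotient of $A$ is projective. Therefore $R=V$, and density follows from Kronecker's theorem. If $\theta_0$ is rational, then $K=R$.
\end{proof}

\section{Proof of the Main Theorems}

In this section $X$ is a compact K\"ahler manifold without divisors, and $f:X\dashrightarrow Y$ is its rational quotient, with general fibre $F$.

\subsection{Currents coming from the base}
Call $X$ \emph{split} if $Y$ is bimeromorphic to $A\times Z_1\times\dots\times Z_k$, where $A$ is a torus and each $Z_i$ is a K\"ahler resolution of an irreducible holomorphic symplectic variety in the sense of \cite{BGL}. In that case $f$ induces a holomorphic map $\alpha:X\to A$.

\begin{lemma}\label{lem:split}
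Some finite \'etale cover of $X$ is split. If $X$ is split, then $\alpha$ is its Albanese map, and the general fibre of $\alpha$ is simply connected.
\end{lemma}

\begin{proof}
Since $a(Y)=0$, the model of $Y$ in Theorem \ref{thm:inputs}(1) has torsion canonical bundle. By \cite{BGL}, a quasi-\'etale cover of it is a product of a torus, irreducible holomorphic symplectic varieties, and Calabi--Yau varieties of dimension at least three. The last are projective, so they do not occur. The normalization of $X$ in this cover is finite, hence \'etale, over $X$.

We have $a(Z_i)=0$ and $\chi(\cO_{Z_i})=1+\frac12\dim Z_i$, so $\pi_1(Z_i)$ is finite \cite{Cam95}. Finite \'etale covers of $Z_i$ have the same Euler characteristic, by the definition of the symplectic factors. Thus $\pi_1(Z_i)=1$. Both remaining assertions follow because a fibration with rationally connected general fibre induces an isomorphism of fundamental groups \cite{Kol,BC}.
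\end{proof}

\begin{lemma}\label{lem:symplectic}
Every pseudo-effective class in $\NS(Z_i)_\R$ is a real combination of classes of divisors.
\end{lemma}

\begin{proof}
The assertion is bimeromorphically invariant. We may thus assume that $Z=Z_i$ has a bimeromorphic morphism $\nu:Z\to S$ to a model as in Theorem \ref{thm:inputs}(1). Let $\dim Z=2m$, and let $\sigma$ generate $H^{2,0}(Z)$. The torsion bundle $K_S$ is trivialized by $\sigma^m$, so $S$ is a primitive symplectic variety. On $H^{1,1}(Z,\R)$ put
\[
q(\gamma)=\int_Z\gamma^2(\sigma\bar\sigma)^{m-1}.
\]
Since $h^{2m-2,0}(Z)=1$, the Hodge--Riemann relations on $H^{2m-1,1}(Z)$ show that $q$ has exactly one positive direction. On classes from $S$, it is a positive multiple of the Beauville--Bogomolov form. That form is rational and nondegenerate on $H^2(S)$, is Lorentzian on $H^{1,1}(S,\R)$, and is seminegative on $\NS(S)$ because $S$ is not projective \cite{BL}.

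Let $\eta\in\NS(Z)_\R$ be pseudo-effective. After subtracting its divisorial negative part, we may assume that $\eta$ is modified nef \cite{Bou}. It is then a limit of classes of positive currents $T$ with analytic singularities in codimension at least two. For these $T\wedge T$ is defined and positive, so $q(\eta)\ge0$.

Write $\eta=\nu^*\beta+E$, with $\beta\in\NS(S)_\R$ and $E$ exceptional. The class of $\sigma$ comes from $H^2(S)$, so the projection formula makes $E$ orthogonal to $\nu^*H^{1,1}(S)$. Hence $q(E)\le0$ and $q(\beta)\ge0$. It follows that $\beta$ lies in the radical of $q|_{\NS(S)}$, which is rational and has dimension at most one. So $\beta$ is a multiple of the class of a line bundle. Moreover $\beta\cdot C=0$ for every curve $C\subset S$, since $q$ identifies the class of $C$ with an element of $\NS(S)_\R$.

The class $\nu^*\beta$ is pseudo-effective, because psh functions on $S$ extend across codimension two. For any K\"ahler class $\omega$ on $S$, Demailly regularization writes the pullback of $\beta+\omega$ to some resolution as a nef class plus an effective divisor. For small $\varepsilon>0$, this presents $\varepsilon(\beta+\omega)$ as the adjoint class of a generalized klt pair on $S$. It is nef by Theorem \ref{thm:inputs}(3). Letting $\omega\to0$ shows that $\beta$ is nef. Theorem \ref{thm:inputs}(2), applied on $Z$, gives $\beta=0$.
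\end{proof}

\begin{proposition}\label{prop:base}
Let $X$ be split. Let $T$ be a closed positive $(1,1)$-current whose class lies in $\NS(X)_\R$ and vanishes on $F$. Then $T=\alpha^*\theta_0$ for a constant semipositive $\theta_0\in\NS(A)_\R$.
\end{proposition}

\begin{proof}
We begin with a standard descent argument, also used in \cite{OAIc}. Take $Y=A\times\prod Z_i$. Let $\mu:\tilde X\to X$ resolve $f$ to a morphism $\tilde f$ of relative dimension $d$, and let $\omega$ be a K\"ahler form on $\tilde X$. If $d>0$, the nonnegative constant $\tilde f_*(\mu^*T\wedge\omega^{d-1})$ is zero by hypothesis. Over the smooth locus, the vertical coefficients of $\mu^*T$ therefore vanish, and by positivity so do the mixed ones. Being closed, $\mu^*T$ is there the pullback of
\[
R=\Bigl(\int_{\tilde X_y}\omega^d\Bigr)^{-1}\tilde f_*(\mu^*T\wedge\omega^d).
\]
By the support theorem, $\mu^*T-\tilde f^*R$ is a real divisor. Since $\tilde f^*$ is an injective morphism of rational Hodge structures, $\{R\}\in\NS(Y)_\R$.

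Write $\{R\}=\theta_0+\sum\eta_i$ according to the factors of $Y$. Restriction to suitable slices shows that each summand is pseudo-effective. By Lemma \ref{lem:symplectic}, the $\eta_i$ are classes of real divisors. As $\mu_*$ kills all divisors, $\{T\}=\alpha^*\theta_0$.

Now write $T=\alpha^*\theta_0+dd^cu$. The function $u$ is constant on smooth fibres of $\alpha$, so it comes from a $\theta_0$-psh function $v$ on $A$. On each translate of $\ker\theta_0$, the function $v$ is psh and bounded above, hence constant. These translates are dense by Lemma \ref{lem:torus}, and $v$ is upper semicontinuous. So $v$ is constant.
\end{proof}

\subsection{Reduction of the structure group}
The construction of $P$ below is a form of Fujiki's \cite{Fuj}.

\begin{proposition}\label{prop:torsor}
Let $T$ be a closed positive $(1,1)$-current on $X$ with class in $\NS(X)_\R$. After passing to a split finite \'etale cover, there are a connected linear algebraic group $G$, an algebraic subgroup $H$, and a principal $G$-bundle $P\to Y_0$ over a Zariski open subset of $Y$, with the following properties.
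\begin{enumerate}
\item No proper subvariety of $P$ dominates $Y$, and every meromorphic map from $P$ to a projective scheme is constant.
\item For every finite-dimensional algebraic $G$-module $W$, the bundle $W_P=P\times^GW$ extends to a coherent sheaf on $Y$ whose natural trivialization over $P$ is meromorphic.
\item $X_0=P/H$ is a Zariski open subset of $X$, compatibly with the maps to $Y$.
\item There are a psh function $\varphi$ of logarithmic growth on $P$ and a real character $\chi$ of $H$ with $\varphi(ph)=\varphi(p)+\chi(h)$. If $\chi$ extends to a real character of $G$, then $\{T\}|_F=0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose a projective model $\tilde f:\tilde X\to Y$, with $\mu:\tilde X\to X$. Write
\[
\mu^*T=\sum t_ic_1(L_i,h_i)+dd^cu,
\]
where $t_i\in\R$, the $L_i$ are very ample on the general fibre, and the $h_i$ are smooth. After modifying $Y$, the sheaves $(\tilde f_*L_i)^\vee$ agree generically with vector bundles $E_i$ of ranks $r_i$. Then $X$ is bimeromorphic to a subvariety $Z$ of the fibre product of the bundles of lines in the $E_i$.

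The fibre product of the frame bundles of the $E_i$ is a principal bundle under $\prod\operatorname{GL}_{r_i}$, and is Zariski open in a projective bundle over $Y$. Let $P$ be a subvariety of it that dominates $Y$ and has least dimension, and let $G$ be the stabilizer of $P$.

Since $a(Y)=0$, a subvariety of $Y\times\PP^N$ dominating $Y$ is a product: the Chow point of its fibre is constant. Hence the image of a dominant component of $P\times_YP$ under $(p,p')\mapsto(y,p^{-1}p')$ is dense in some $Y\times B$. For general $g\in B$, the set $P\cap Pg$ dominates $Y$, so $Pg=P$. Thus $B\subset G$, and $P$ is a principal $G$-bundle over some $Y_0$.

Replace $Y$ by a smooth model of $P/G^0$ to make $G$ connected, and then apply Lemma \ref{lem:split}. Each step replaces $X$ by a finite \'etale cover and preserves the minimality of $P$. By minimality, the level sets of a nonconstant meromorphic function on $P$ do not dominate $Y$. Such a function would descend to $Y$, which is impossible. This proves (1).

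Every $W$ is a subquotient of a $\prod\operatorname{GL}_{r_i}$-module. A $G$-stable subspace of such a module defines a meromorphic section of a Grassmann bundle over $Y$. This proves (2).

A frame $p\in P_y$ identifies $Z_y$ with a subvariety $F'\subset\prod\PP^{r_i-1}$. By (1), $F'$ is independent of the general $p$, and hence $G$-stable. Invariant rational functions on $F'$ give meromorphic functions on $X$. So by Rosenlicht's theorem some point $([e_i])_i\in F'$ has dense orbit. Let $H$ be its stabilizer. The map $\pi(p)=([pe_i])_i$ identifies $P/H$ bimeromorphically with $X$. The locus where this fails to be an open embedding does not dominate $Y$, by (1). Shrinking $Y_0$ gives (3).

After a further shrinking, $pe_i$ is a nowhere vanishing section of $\pi^*L_i^{-1}$, meromorphic at the boundary of $P$. Put
\[
\varphi=\pi^*u+\sum t_i\log|pe_i|^2_{h_i^{-1}}.
\]
This has logarithmic growth and $dd^c\varphi=\pi^*T$. If $H$ acts on $e_i$ by $\chi_i$, then $\varphi$ transforms by $\chi=\sum t_i\log|\chi_i|^2$. On a fibre $G/H$, the bundle $L_i^{-1}$ is associated with $\chi_i$, while characters of $G$ give trivial bundles. So if $\chi$ extends to $G$, then $\{T\}$ vanishes on $G/H$. For general $F$, the complement of $G/H$ in $F$ has codimension at least two, and (4) follows.
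\end{proof}

We keep this notation in the next subsection. By (1), any proper subvariety of $P$ can be removed by shrinking $Y_0$.

\subsection{A Liouville theorem}

\begin{lemma}\label{lem:solvable}
Let $W$ be an algebraic $G$-module of dimension $r$. Suppose that the trivial bundle $P\times W$ has a semipositive singular metric with $\|w\|_{pg}=e^{\psi(g)}\|gw\|_p$, for a real character $\psi$ of $G$. Then the image of $G$ in $\operatorname{PGL}(W)$ is solvable.
\end{lemma}

\begin{proof}
The weight of the determinant metric is a psh function on $P$ that transforms by a real character of $G$. Its curvature therefore descends to a closed positive current $\eta$ on $Y_0$. The class of $\eta$ is a real combination of Chern classes of line bundles attached to characters of $G$, and these extend to $Y$. Thus the extension of $f^*\eta$ from $X_0$ to $X$ has class in $\NS(X)_\R$, trivial on $F$. Proposition \ref{prop:base} gives
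\[
f^*\eta=\alpha^*\theta_0.
\]

The induced metric on $\End W$ descends to $(\End W)_P$. Let $(V,h)$ be the pullback of this bundle to $X_0$. Its determinant is flat. Since $\End W\otimes\det W=W\otimes\bigwedge^{r-1}W$, the metric $he^{-u}$ is semipositive for local potentials $u$ of $\alpha^*\theta_0$.

For a general fibre $X_t$ of $\alpha$, Lemma \ref{lem:connection} shows that $V$ is unitary flat on $X_t\cap X_0$. This set has complement of codimension at least two in $X_t$, so it is simply connected by Lemma \ref{lem:split}. Hence $V$ is trivial there, and all its holomorphic sections are parallel. Let $\mathcal V$ be the reflexive extension of $V$ to $X$, and put $\mathcal U=(\alpha_*\mathcal V)^{\vee\vee}$. By generic base change, $\alpha^*\mathcal U=V$ on a Zariski open set. The metric descends to $\mathcal U$ on a Zariski open subset of $A$, and satisfies the hypotheses of Lemma \ref{lem:connection} for $\theta_0$.

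Consequently, each constant vector field in $K=\ker\theta_0$ lifts to a holomorphic derivation of $\mathcal U$ on that subset. The derivation extends to $A$, since $\mathcal U$ is reflexive and $A$ has no divisors. The singular locus of $\mathcal U$ is then $K$-invariant, hence empty by Lemma \ref{lem:torus}. Integrating the derivations shows that $\mathcal U$ is isomorphic to its translates by $K$. The translations with this property form a constructible subgroup of $A$. It is dense, so it is all of $A$. By the theorem of Matsushima and Morimoto \cite{Mat,Mor}, the homogeneous bundle $\mathcal U$ has a complete flag of subbundles.

Pull this flag back to $V$. On a general fibre $G/H$ of $f$, its members are spanned by holomorphic sections of the trivial bundle $V|_{G/H}$, and such sections are constant by Hartogs' theorem. So the flag defines a $G$-equivariant meromorphic map from $P$ to the variety of complete flags of $\End W$. This map is constant by Proposition \ref{prop:torsor}(1). Hence $G$ preserves a complete flag in $\End W$.
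\end{proof}

\begin{proposition}\label{prop:liouville}
Let $\rho:\C^*\to G$ be a one-parameter subgroup on which every character of $G$ is trivial. Let $\varphi\not\equiv-\infty$ be a psh function of logarithmic growth on $P$ such that
\[
\varphi(p\rho(t))=\varphi(p)+c\log|t|.
\]
Then $c=0$.
\end{proposition}

\begin{proof}
\emph{Step 1: degenerate directions.}
View $\mathfrak g=\operatorname{Lie}G$ as a space of holomorphic vector fields on $P$. For a psh function $u$ of logarithmic growth, set
\[
\mathfrak h(u)=\{\xi\in\mathfrak g:\ \xi\bar\xi u=0\}.
\]
If $\xi\in\mathfrak h(u)$, positivity gives $\iota_\xi\partial\bar\partial u=0$, so $\xi u$ is holomorphic. Quasi-psh functions have locally integrable first derivatives, so $\xi u$ has at most poles at the boundary. It is therefore constant. Thus $\mathfrak h(u)=\{\xi:\xi u\text{ is constant}\}$, which is a Lie subalgebra.

Suppose that $N$ is a connected normal algebraic subgroup of $G$ with $\operatorname{Lie}N\subset\mathfrak h(u)$. Then $u(pn)-u(p)$ is a continuous homomorphism $N\to\R$. By logarithmic growth it vanishes on unipotent one-parameter subgroups, so it is a real character. Real characters of a connected normal subgroup extend to $G$, as one sees after dividing by the unipotent radical of $G$. Hence
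\begin{equation}\label{eq:semi}
u(pn)=u(p)+\psi(n)\qquad(n\in N)
\end{equation}
for a real character $\psi$ of $G$.

\medskip
\emph{Step 2: making them algebraic.}
Choose a maximal torus $D\simeq(\C^*)^l$ containing the image of $\rho$, with maximal compact subgroup $D_c$. Put $\varphi_1(p)=\max_{k\in D_c}\varphi(pk)$. Fix $p_0$ with $\varphi(p_0)>-\infty$, and let $\lambda$ be a subgradient at $0$ of the convex function $x\mapsto\varphi_1(p_0e^x)$ on $\R^l$. By Kiselman's minimum principle \cite{Kis},
\[
\varphi_2(p)=\inf_{x\in\R^l}\bigl(\varphi_1(pe^x)-\lambda(x)\bigr)
\]
is psh. It is finite at $p_0$, has logarithmic growth, and has the same weight $c$ under $\rho$. Moreover $\operatorname{Lie}D\subset\mathfrak h(\varphi_2)$.

Decompose $\mathfrak h(\varphi_2)$ into weight spaces for $D$. Vectors of nonzero weight are nilpotent, and the centralizer of $D$ is the product of $D$ and a unipotent group. So $\mathfrak h(\varphi_2)$ is spanned by $\operatorname{Lie}D$ and nilpotent elements, and is therefore algebraic. The intersection $\mathfrak n$ of its conjugates is the Lie algebra of a connected normal algebraic subgroup $N$.

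It suffices to prove that $G'=G/N$ is solvable. Indeed, a one-parameter subgroup of a connected solvable group that is killed by all characters is trivial. So $\rho$ will lie in $N$, and \eqref{eq:semi} for $\varphi_2$ will give $c=0$.

Choose finitely many $g_j\in G$ with $\mathfrak n=\bigcap_j\operatorname{Ad}(g_j)\mathfrak h(\varphi_2)$, and put $\varphi_3(p)=\sum_j\varphi_2(pg_j)$. Then $\mathfrak h(\varphi_3)=\mathfrak n$. With $\psi$ as in \eqref{eq:semi} for $\varphi_3$, define
\[
\Phi(p,gN)=\Phi_p(gN)=\varphi_3(pg)-\psi(g).
\]
This is psh on $P\times G'$. It has logarithmic growth, because points of $G'$ have lifts to $G$ of polynomially bounded norm. It also satisfies
\begin{equation}\label{eq:equiv}
\Phi_{pg}(x)=\Phi_p(gx)+\psi(g).
\end{equation}

\medskip
\emph{Step 3: the $L^2$ forms do not depend on $p$.}
Take smooth compactifications $\bar P$ and $\bar G'$, the second projective, with boundary divisors defined by $s_P$ and $s$. For a large integer $C$, the function $\hat\Phi=\Phi+C\log|s_Ps|^2$ is quasi-psh on $\bar P\times\bar G'$. For each $m$, the coherent ideal $\cI(m\hat\Phi)$ defines a meromorphic map from $P$ to the Hilbert scheme of $\bar G'$. This map is constant, with value $\cI_m$, say. The theorems of Fubini and Ohsawa--Takegoshi give $\cI(m\hat\Phi_p)=\cI_m$ for all $m$ and almost all $p$. For those $p$, the finite-dimensional space
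\[
W_m=H^0\bigl(\bar G',K_{\bar G'}(mC\operatorname{div}s)\otimes\cI_m\bigr)
\]
is exactly the space of holomorphic top forms $w$ on $G'$ with
\begin{equation}\label{eq:norm}
\|w\|_p^2=\int_{G'}|w|^2e^{-m\Phi_p}<\infty.
\end{equation}
By \eqref{eq:equiv}, $W_m$ is stable under left translations. It is thus an algebraic $G'$-module.

\medskip
\emph{Step 4: there are many such forms.}
Let $\kappa$ be a smooth compactly supported probability measure on $P$. The function $\Psi=\int\Phi_p\,d\kappa(p)$ is smooth and psh on $G'$. Its Levi form at the identity is $\xi\mapsto\int\xi\bar\xi\varphi_3\,d\kappa$. For each $\xi\notin\mathfrak n$ this is positive for some $\kappa$. By compactness of the unit sphere of $\mathfrak g/\mathfrak n$, a single $\kappa$ makes it positive definite.

The manifold $G'$ is affine. By H\"ormander's $L^2$ estimates, for $m$ large the holomorphic top forms that are square integrable for $e^{-m\Psi}$ generate $1$-jets at the identity. By Lemma \ref{lem:average}, all these forms belong to $W=W_m$. The equivariant evaluation map $G'\to\PP(W^\vee)$ is therefore an immersion. So $G'\to\operatorname{PGL}(W)$ has finite kernel.

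\medskip
\emph{Step 5: conclusion.}
Apply the positivity of direct images to $P\times\bar G'\to P$ and the weight $m\Phi$. After shrinking $Y_0$, the direct image is $\cO_P\otimes W$, so \eqref{eq:norm} is a semipositive metric on this bundle. By \eqref{eq:equiv},
\[
\|w\|_{pg}^2=e^{-m\psi(g)}\|gw\|_p^2.
\]
Lemma \ref{lem:solvable} shows that the image of $G'$ in $\operatorname{PGL}(W)$ is solvable. By Step 4, the connected group $G'$ is solvable.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:real}]
Let $X'$ be a split cover of $X$, and let $T$ be a current on $X'$ as in the statement. Apply Proposition \ref{prop:torsor}; the further cover does not change $F$. Let $D_H$ be a maximal torus of $H^0$. By Proposition \ref{prop:liouville}, $\chi$ vanishes on every one-parameter subgroup of $D_H$ that is killed by the characters of $G$. By linear algebra, $\chi$ agrees on $D_H$ with a real character of $G$. A real character of $H$ is determined by its restriction to $D_H$, so $\chi$ extends to $G$. Hence $\{T\}|_F=0$, and Proposition \ref{prop:base} applies on $X'$.
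\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The pullback of $c_1(L)$ to $X'$ is $\alpha^*\theta_0$. Since $\alpha^*$ is injective, $\theta_0$ is rational. It vanishes by Lemma \ref{lem:torus}.
\end{proof}

\subsection{Fourfolds}

\begin{lemma}\label{lem:bundle}
Let $g:M\to U$ be a proper open surjective holomorphic map with connected fibres between K\"ahler manifolds. Suppose that a connected semisimple complex group $S$ acts on $M$, preserving each fibre and acting transitively on the general one. Then $g$ is a submersion whose fibres are flag manifolds.
\end{lemma}

\begin{proof}
A compact K\"ahler orbit of $S$ is a flag manifold, so a maximal compact subgroup $S_c$ is transitive on the general fibre. By openness, any two points of a fibre are limits of pairs of points in general fibres. Hence $S_c$ is transitive on every fibre. The reduced fibres are thus the leaves of a regular holomorphic foliation, and they are flag manifolds. As these are simply connected, Reeb stability gives a submersion from $M$ onto a smooth leaf space. The leaf space maps bijectively, hence isomorphically, to $U$.
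\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:four}]
If $X$ is not uniruled, then $c_1(X)=0$ by Theorems \ref{thm:inputs}(1) and \ref{thm:main}. The Beauville--Bogomolov decomposition gives (1), since there can be no projective factor.

Let $X$ be uniruled and split. As $a(Y)=0$, we may take $Y$ to be a K3 surface or a torus of dimension two or three. We will use the following remark. If $X$ is fibred over a surface, then a very general fibre contains no curve that is isolated in the cycle space of that fibre. Otherwise one of the countably many compact components of the relative cycle space would be generically finite over the base, and its curves would sweep out a divisor.

\medskip
\noindent\textbf{Case 1: $\dim Y=2$.}
Contract all curves of $Y$ to get a surface $\Sigma$ with rational double points and no curves. The map $g:X\dashrightarrow\Sigma$ is holomorphic, since the fibres of a resolution of its indeterminacy are projective and so map to points. It is equidimensional because $X$ has no divisors. By the remark, the rational surface $F$ has no negative curves, so it is $\PP^2$ or $\PP^1\times\PP^1$.

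Near any point, write $\Sigma=U/\Gamma$ with $U$ a ball and $\Gamma$ acting freely off the origin. The normalized pullback $M\to U$ is \'etale over $X$ by purity, and $\Gamma$ acts freely on $M$. The direct image $\mathfrak a$ of $T_{M/U}$ is reflexive, hence locally free. Its Killing form is generically nondegenerate. As $\Sigma$ has no curves, the form degenerates at most on a finite set, and therefore nowhere. By the rigidity of semisimple Lie algebras, $\mathfrak a$ is locally a constant bundle of Lie algebras. Integrating it and applying Lemma \ref{lem:bundle}, we find that $M\to U$ is a submersion with all fibres isomorphic to $F$. Since $\chi(\cO_F)=1$ and $\Gamma$ acts freely on the central fibre, $\Gamma$ is trivial. So $\Sigma=Y$, and $g$ is a fibre bundle by the Fischer--Grauert theorem.

\medskip
\noindent\textbf{Case 2: $Y=A$ is a three-dimensional torus.}
Here $f$ is holomorphic. The sheaf $\mathcal E=(f_*T_{X/A})^{\vee\vee}$ has rank three and is self-dual by its Killing form. It has no subsheaf of rank one, since the zeros of the corresponding vector fields would form a divisor. By duality it has none of rank two. So $\mathcal E$ is stable for every K\"ahler class $\omega$. It is not unitary flat, because $\pi_1(A)$ is abelian. Hence $c_2(\mathcal E)\cdot\omega>0$ for all $\omega$, by \cite{BS}.

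As in \cite{Vik}, view $c_2(\mathcal E)$ as a nonzero rational semipositive bivector. Its image defines a subtorus $B$, polarized by the inverse of the bivector. Since $a(A)=0$, the quotient $\Sigma=A/B$ has dimension two, and $B$ is an elliptic curve.

A very general fibre of $g:X\to\Sigma$ is ruled over $B$ and has no isolated curves. It is therefore $\PP^1\times B$. Indeed, by Atiyah's classification every other minimal ruled surface over $B$ has an isolated section, or is the symmetric square of $B$ and has three isolated bisections.

The centre of $g_*T_{X/\Sigma}$ is thus a line bundle mapping nontrivially, hence isomorphically, to $\cO_\Sigma\otimes\operatorname{Lie}B$. Its generator integrates to an action of $B$ on $X$ lifting the translations. The points of $A$ over which $f$ has a fibre of dimension at least two form a $B$-invariant set. This set is finite because $X$ has no divisors, so it is empty. As in Case 1, $g_*T_{X/A}$ is locally a constant bundle of Lie algebras $\mathfrak{sl}_2$. Lemma \ref{lem:bundle} shows that $f$ is a $\PP^1$-bundle. The action of $B$ identifies every fibre of the submersion $g$ with $\PP^1\times B$, and Fischer--Grauert applies again.
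\end{proof}

\section{Examples}

Fix $r\in\{2,3\}$, and a K3 surface $S$ with $\operatorname{Pic}S=\mathbb ZH$ and $H^2=2r$. On $M_0=S^{[2]}$ we have $\operatorname{Pic}M_0=\mathbb ZH\oplus\mathbb Z\delta$, and the Beauville--Bogomolov form satisfies $q(H)=2r$ and $q(\delta)=-2$. The nef cone is spanned by $H$ and $3H-4\delta$ if $r=2$, and by $H$ and $2H-3\delta$ if $r=3$ \cite[Section 13]{BM}. Put
\[
h=(r+2)H-2r\delta,\qquad \ell=2H-(r+2)\delta.
\]
Then $h$ is ample, $q(h,\ell)=0$ and $q(\ell)=-2(r^2+4)$. Give $M_0$ the hyperk\"ahler metric with K\"ahler class $h$. The associated action of $\operatorname{SU}(2)$ on cohomology fixes $\ell$.

Since $H$ is very ample, evaluation on subschemes of length two defines a vector bundle $K$ of rank $r$, with $c_1(K)=\delta-H$:
\[
0\to K\to H^0(S,H)\otimes\cO_{M_0}\to H^{[2]}\to0.
\]

\begin{lemma}\label{lem:kernel}
The bundle $K$ is $h$-stable, and $c_2(\End K)$ is $\operatorname{SU}(2)$-invariant.
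\end{lemma}

\begin{proof}
Let $K'\subset K$ have rank strictly between $0$ and $r$, and put $D=-c_1(K')$. No nonzero section of $H$ vanishes at a general pair of points, so $K'$ is not generically a constant subspace of $H^0(S,H)$. Its Pl\"ucker coordinates thus give $h^0(D)\ge2$. The moving part $aH-b\delta$ of $|D|$ has $a\ge1$ and $b^2\le ra^2$. For $r=2,3$, these inequalities between integers imply $a(r+2)-2b\ge r$. Hence
\[
q(D,h)\ge2r\bigl(a(r+2)-2b\bigr)\ge2r^2=q(H-\delta,h).
\]
The degree is a positive multiple of $q(\cdot,h)$, so $\deg K'\le\deg K<0$. This proves stability.

Let $\tau:\operatorname{Bl}_\Delta(S\times S)\to M_0$ be the double cover, with exceptional divisor $E=\tau^*\delta$. Subscripts denote pullbacks from the two factors, and $o$ is the class of a point of $S$. The bundle $\tau^*H^{[2]}$ is an extension of $H_2$ by $H_1-E$. Using $c_2(\End K)=c_1(K)^2-2r\operatorname{ch}_2(K)$ and $H_1E=H_2E$, we get
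\begin{align*}
\tau^*c_2(\End K)&=(H_1+H_2-E)^2+r\bigl((H_1-E)^2+H_2^2\bigr)\\
&=\tfrac14\tau^*\ell^2+\tfrac{r^2}4\bigl(8(o_1+o_2)-E^2\bigr).
\end{align*}
For $\gamma=u+x\delta$ with $u\in H^2(S)$, we have $o_i\cdot\tau^*\gamma^2=u^2-x^2$ and $E^2\cdot\tau^*\gamma^2=-4u^2+24x^2$. Therefore
\[
\bigl(8(o_1+o_2)-E^2\bigr)\cdot\tau^*\gamma^2=20\,q(\gamma).
\]
Since $H^4(M_0,\Q)=\operatorname{Sym}^2H^2(M_0,\Q)$, and $q$ and $\ell$ are invariant, so is $c_2(\End K)$.
\end{proof}

Let $M$ be a very general fibre of the twistor family of $(M_0,h)$. By \cite{Ver95}, its rational Hodge classes are $\operatorname{SU}(2)$-invariant and its subvarieties are trianalytic. In particular $\NS(M)_\Q=\Q\ell$, so every line bundle on $M$ has degree zero.

\begin{lemma}\label{lem:nosub}
The fourfold $M$ has no proper subvarieties of positive dimension.
\end{lemma}

\begin{proof}
Such a subvariety would be a trianalytic surface, and its normalization $Z$ would be a K3 surface or a torus \cite{Ver99}. Let $\Lambda=\ell^\perp\subset H^2(M,\Q)$, of dimension $22$, and let $\Pi\subset\Lambda_\R$ be the span of the three K\"ahler classes. No nonzero vector of $\Lambda$ is orthogonal to $\Pi$, so no proper rational subspace of $\Lambda_\R$ contains $\Pi$.

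On $\Lambda$, write $\int_Zxy=q(Ux,y)$ with $U$ a rational endomorphism. It commutes with $\operatorname{SU}(2)$, so it acts on $\Pi$ by a scalar $\lambda>0$. This scalar is rational because $h\in\Pi$. Hence $U=\lambda$ on all of $\Lambda$. Thus $Z$ is a K3 surface and $(\Lambda,\lambda q)\simeq H^2(Z,\Q)$.

Since $22$ is even and the K3 lattice is unimodular, the absolute discriminant of $\Lambda$ must be a square. But $H^2(M,\mathbb Z)$ has absolute discriminant $2$ and $|q(\ell)|=2(r^2+4)$. So modulo squares that discriminant is $r^2+4\in\{8,13\}$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:examples}]
For $n\le3$, a point or a rational curve has codimension one or two. The case $n=4$ is Vikash's theorem \cite{Vik}.

By Lemma \ref{lem:kernel} and \cite[Theorems 2.5 and 11.1]{Ver96}, the Hermite--Einstein connection on $K$ induces a $\operatorname{PU}(r)$-connection with $\operatorname{SU}(2)$-invariant curvature. It defines a holomorphic $\PP^{r-1}$-bundle $p:X_{r+3}\to M$. The total space is uniruled, and it is K\"ahler because the relative anticanonical bundle is relatively ample.

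We claim that the holonomy is all of $\operatorname{PU}(r)$. It is connected since $M_0$ is simply connected, and irreducible since $K$ is stable. The only other possibility is therefore $\operatorname{SO}(3)$, for $r=3$. In that case $\operatorname{Sym}^2K^\vee$ would contain a line subbundle $N$ of nondegenerate forms on $M_0$. This would give $3c_1(N)=2(H-\delta)$, which is impossible.

Write $X=X_{r+3}$. The bundle $V_m=p_*(K_{X/M}^{-m})$ is associated with an irreducible representation of the holonomy group. It is Hermite--Einstein of degree zero, hence stable. All coherent sheaves on $M$ have degree zero, so $V_m$ has no nonzero subsheaf of smaller rank. If a proper subvariety of $X$ dominated $M$, the sections vanishing on it would form such a subsheaf for large $m$. By Lemma \ref{lem:nosub}, every proper subvariety of $X$ therefore lies in a fibre of $p$, and has codimension at least four. This settles $n=5$ and $n=6$, and proves the last assertion of the theorem.

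For $n=7$, take $\PP(T_M)$. The same argument applies, since the symmetric powers of the standard representation of $\operatorname{Sp}(2)$ are irreducible. This property of tangent bundles is known for very general hyperk\"ahler manifolds; see \cite{FWWZ}.

For $n\ge8$, take $X_5\times A$, where $A$ is a torus of dimension $n-5\ge3$ without nontrivial subvarieties. A proper subvariety either lies over a point of $A$ and has codimension at least three, or dominates $A$. In the second case its general fibre over $A$ has codimension at least four in $X_5$.
\end{proof}

Finally, the torus cannot be omitted from Theorem \ref{thm:real}.

\begin{example}\label{ex:real}
\normalfont
Let $\Lambda=\mathbb Z[\sqrt2]^4$, with its standard $\mathbb Z[\sqrt2]$-valued symplectic form. The two real embeddings give $\Lambda\otimes\R=V_1\oplus V_2$, with symplectic forms $\theta_1$ and $\theta_2$. Choose very general complex structures on $V_1$ and $V_2$ for which these forms have type $(1,1)$ and signatures $(2,0)$ and $(1,1)$. Let $A$ be the resulting torus. A class in $\NS(A)$ is fixed by all conjugates of the complex structure under $\operatorname{Sp}(V_1)\times\operatorname{Sp}(V_2)$, hence by this group. So $\NS(A)_\R=\R\theta_1\oplus\R\theta_2$. The two coefficients of a nonzero rational class are conjugate and nonzero, so such a class is indefinite. Thus $A$ has no divisors, while $\theta_1$ is semipositive and nonzero.
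\end{example}

\end{document}
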